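\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Ib}{\overline{I}}
\newcommand{\mcIb}{\overline{\mathcal{I}}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\crs}{\mathrm{cr}}
\newcommand{\sst}{\mathrm{st}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
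\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cind}{c-Ind}

\begin{document}
\title[Invariant norms and multiplicities for $\GL_n$]{On the Breuil--Schneider and semistable Breuil--M\'ezard conjectures for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$, with $p$ odd. We prove the Breuil--Schneider conjecture for $\GL_n(F)$, for every $n$: the locally algebraic representation attached to a regular de Rham representation carries an invariant norm. No condition is imposed on the ramification of $F$, on the size of the weights, or on the monodromy operator, and the locally algebraic representation may be reducible.

When $p \nmid 2n$ we also prove the Breuil--M\'ezard conjecture for all regular potentially semistable deformation rings in dimension $n$. The same argument gives an automorphy lifting theorem for conjugate self-dual representations whose only local hypothesis above $p$ is that they are regular and de Rham.
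\end{abstract}
\maketitle

\section{Introduction}
\subsection{Types and their reductions}
Let $F/\Q_p$ be a finite extension with valuation ring $\mcO_F$ and maximal ideal $\mathfrak{m}$. Put $G = \GL_n(F)$ and $K = \GL_n(\mcO_F)$. Let $r$ be an $n$-dimensional de Rham representation of the absolute Galois group $G_F$ that is \emph{regular}, meaning that its Hodge--Tate weights are distinct at each embedding of $F$. These weights determine an algebraic representation $V_\lambda$ of $G$, and the Weil--Deligne representation of $r$ determines a smooth representation $\pi_{\mathrm{sm}}(r)$. The inertial type $\tau$ of $r$ determines two representations $\sigma^{\crs}(\tau)$ and $\sigma^{\sst}(\tau)$ of a finite quotient $\GL_n(\mcO_F/\mathfrak{m}^m)$ of $K$. For $n = 2$ the basic examples are the principal series of $\GL_2(\mcO_F/\mathfrak{m}^m)$. Schein and Waxman~\cite{SW} decomposed their reductions modulo $p$, with a view to the mod $p$ Langlands correspondence over ramified fields.

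Two conjectures describe the arithmetic meaning of integral structures on these representations. The conjecture of Breuil and M\'ezard~\cite{BM, EG14, EG23} says that the Jordan--H\"older multiplicities of reductions of types, such as those computed in~\cite{SW}, govern the special fibres of potentially semistable deformation rings. The conjecture of Breuil and Schneider~\cite[Conjecture~4.3]{BS} says that $\BS(r) = \pi_{\mathrm{sm}}(r) \otimes V_\lambda$ has a $G$-invariant norm, and conversely that a representation of this shape with an invariant norm comes from some $r$. The converse is a theorem of Hu~\cite{Hu}.

Outside the case of $\GL_2(\Q_p)$, the existence of the norm was proved for supercuspidal $\pi_{\mathrm{sm}}(r)$ in~\cite{BS} and for indecomposable Weil--Deligne representations by Sorensen~\cite{Sor}. It was proved in~\cite{CEG} for generic potentially crystalline $r$ lying on an automorphic component of a deformation ring, a hypothesis verified there in some cases of small weight. Pyvovarov~\cite{Pyv} allowed monodromy, keeping the hypotheses of genericity and automorphy. The known cases of the Breuil--M\'ezard conjecture include $\GL_2(\Q_p)$, beginning with~\cite{Kis09}, two-dimensional potentially Barsotti--Tate representations~\cite{GK}, and generic tame types over unramified fields~\cite{LLHLM}. More recently, Bartlett, Le Hung and Levin~\cite{BLL} treated three-dimensional potentially crystalline representations of minimal regular weight over any $F$, and Jiang~\cite{Jia} proved a classicality theorem for Hilbert modular forms of parallel weight.

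\subsection{Main results}
Throughout the paper $p$ is odd, while $F$ and $n$ are arbitrary.

\subsubsection{Invariant norms}
The following is proved in \S\ref{sec:norms}. Together with~\cite{Hu}, it settles the Breuil--Schneider conjecture for odd $p$.

\begin{thm} \label{thm:bs}
Let $r : G_F \to \GL_n(\overline{\Q}_p)$ be regular and de Rham. Then $\BS(r)$ admits a $G$-invariant norm. If $p \nmid n$, then $\BS(r)$ embeds in an admissible unitary Banach representation of $G$.
\end{thm}

When $r$ is not generic, $\BS(r)$ is reducible, and the existence of a norm is stronger than the existence of a non-zero unitary completion. It is the stronger statement, as formulated in~\cite{BS}, that we prove.

\subsubsection{Multiplicities}
Let $\overline{r} : G_F \to \GL_n(\F)$ be continuous, where $\F$ is a sufficiently large finite field of characteristic $p$. Write $R^{\lambda,\tau,\crs}$ and $R^{\lambda,\tau,\sst}$ for its potentially crystalline and potentially semistable lifting rings of weight $\lambda$ and type $\tau$, and $e$ for the Hilbert--Samuel multiplicity. The following is proved in \S\ref{sec:mult}.

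\begin{thm} \label{thm:bm}
Suppose $p \nmid 2n$. There are integers $\mu_\sigma(\overline{r}) \geq 0$, indexed by the Serre weights $\sigma$, such that for all $\lambda$ and $\tau$ and for $* \in \{\crs,\sst\}$ we have
$$ e(R^{\lambda,\tau,*} \otimes \F) = \sum_\sigma \big[\, \overline{\sigma^{*}(\tau) \otimes V_\lambda} : \sigma \,\big] \, \mu_\sigma(\overline{r}).$$
\end{thm}

\subsubsection{Automorphy}
The following is proved in \S\ref{sec:global}.

\begin{thm} \label{thm:alt}
Let $\widetilde{F}$ be an imaginary CM field, and suppose that $p > 2(n+1)$ and $\zeta_p \notin \widetilde{F}$. Let $\rho : G_{\widetilde{F}} \to \GL_n(\overline{\Q}_p)$ be continuous and unramified almost everywhere, with $\rho^c \simeq \rho^\vee \varepsilon^{1-n}$, where $\varepsilon$ is the cyclotomic character. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $\rho$ is regular and de Rham at every place above $p$;
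\item $\overline{\rho}$ is irreducible on $G_{\widetilde{F}(\zeta_p)}$ and arises from a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n(\mathbb{A}_{\widetilde{F}})$.
\end{enumerate}
Then $\rho$ arises from such an automorphic representation.
\end{thm}

\subsubsection{The method}
All three theorems come from a study of the locally algebraic vectors in the fibres of a patched module. The potentially crystalline components are handled by potential diagonalizability (Proposition~\ref{pro:pd}). Two problems remain. We must reach the components with non-zero monodromy, which is a form of level raising at $p$. We must also show that a map out of a reducible $\BS(r)$ does not kill its generic socle, which is a form of Ihara's lemma at $p$.

We solve both by letting the weight vary. At a de Rham point with general Hodge filtration, the space of deformations that preserve a certain filtration of the $(\varphi,\Gamma)$-module is smooth. This holds even where many components of $R^{\lambda,\tau,\sst}$ meet. Potentially crystalline points are dense in this space, and we deduce that it coincides locally with a patched eigenvariety. That gives level raising. Smoothness also gives a multiplicity one statement at non-generic points, and a divisibility argument with intertwining operators turns this into Ihara's lemma.

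We use the patched eigenvarieties of Breuil, Hellmann and Schraen~\cite{BHS} and of Breuil and Ding~\cite{BD}. Their relation to automorphy lifting is a theme of~\cite{BHS}. Smoothness at non-critical points goes back to Bella\"iche and Chenevier~\cite{BC}; see Ding~\cite{Ding} for points of Steinberg type. Freeness is deduced from smoothness as in Diamond's form of the Taylor--Wiles method. The shape of our Ihara lemma is the one suggested by the correspondence in families of Emerton and Helm~\cite{EH}.

\subsection{Overview of the paper}
Section~\ref{sec:prelim} fixes conventions and collects the results that we quote. The smooth deformation spaces are constructed in \S\ref{sec:def} and compared with eigenvarieties in \S\ref{sec:lalg}. The main theorems are deduced in \S\ref{sec:proofs}. The last section, which can be read on its own, contains the proof of Proposition~\ref{pro:pd}.

\section{Preliminaries} \label{sec:prelim}
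\subsection{Notation}
Put $d = [F:\Q_p]$ and $b = n^2 + dn(n-1)/2$, and fix a uniformizer $\varpi$ of $F$. Coefficients lie in a finite extension $E/\Q_p$, with ring of integers $\mcO$ and residue field $\F$, which we enlarge whenever convenient. The letter $\kappa$ denotes an embedding $F \to E$. Our normalizations are those of~\cite{CEG}. In particular, uniformizers correspond to geometric Frobenius elements, and $\varepsilon$ has Hodge--Tate weight $-1$.

\subsubsection{Weights}
A weight is a tuple of integers $\mu = (\mu_{\kappa,j})$, with $1 \leq j \leq n$. Put $h_{\kappa,j}(\mu) = j - 1 - \mu_{\kappa,j}$. Thus $\lambda$ is dominant for the upper triangular Borel subgroup exactly when $h_{\kappa,1}(\lambda) < \dots < h_{\kappa,n}(\lambda)$ for all $\kappa$. In this case $V_\lambda$ is the irreducible algebraic representation of highest weight $\lambda$. A de Rham representation has weight $\lambda$ if its Hodge--Tate weights are the $h_{\kappa,j}(\lambda)$.

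\subsubsection{Weil--Deligne representations} \label{sec:wd}
We write a Weil--Deligne representation as $(W,N)$, without assuming that Frobenius acts semisimply. Put $W(1) = W \otimes |\cdot|$. The \emph{slope} of an irreducible $W$ is the valuation of its Frobenius eigenvalues, normalized so that $W(1)$ has slope one less than $W$. The operator $N$ lowers slopes by one.

By~\cite{Ber} and~\cite[\S4]{BS}, a de Rham $(\varphi,\Gamma)$-module over the Robba ring amounts to a pair $(W,N)$ together with a Hodge filtration on $W$ for each $\kappa$. It has the form $D_{\mathrm{rig}}(r)$ exactly when these data are weakly admissible~\cite{CF}. An extension of two de Rham modules is de Rham if, for each $\kappa$, all weights of the submodule are smaller than all weights of the quotient; this is because $H^1(G_F, t^k B_{\mathrm{dR}}^+) = 0$ for $k > 0$.

\subsubsection{Types}
We use the types of~\cite{SZ}; see~\cite[\S3]{CEG} and~\cite[\S8.2]{EG23}. An irreducible smooth representation of $G$ contains $\sigma^{\crs}(\tau)$ if and only if its parameter has inertial type $\tau$ and $N = 0$. A generic one contains $\sigma^{\sst}(\tau)$ if and only if its parameter has inertial type $\tau$. Here the parameter of $\pi$ is $\mathrm{rec}(\pi \otimes |\det|^{(1-n)/2})$. The representation $\pi_{\mathrm{sm}}(r)$ is the standard module whose Langlands quotient has parameter $\mathrm{WD}(r)^{F\text{-ss}}$.

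\subsection{Induced representations} \label{sec:induced}
Let $W_1, \dots, W_s$ be absolutely irreducible representations of the Weil group, listed in order of non-decreasing slope, of dimensions $n_i$ adding up to $n$. Put $m_i = n_1 + \dots + n_i$. A pair $i < j$ is \emph{linked} if $W_i \simeq W_j(1)$. Let $P = L N_P$ be the upper triangular parabolic subgroup with $L = \prod_i \GL_{n_i}(F)$, and let $\overline{P}$ be its opposite. Let $\pi_L = \bigotimes_i \pi_i$, where $\pi_i$ is the supercuspidal representation with $\mathrm{rec}(\pi_i \otimes |\det|^{(1-n)/2}) = W_i$.

Characters of $(F^\times)^s$ are viewed as characters of $L$ through the determinants. Let $\Psi$ be the torus of unramified characters $\psi = (\psi_i)$, with coordinates $z_i = \psi_i(\varpi)$. Let $I(\psi)$ and $\Ib(\psi)$ be the normalized inductions of $\pi_L \otimes \psi$ from $P$ and from $\overline{P}$. They are the fibres of families $\mcI$ and $\mcIb$ over $\Psi$, which are finitely generated representations of $G$. We abbreviate $I = I(1)$ and $\Ib = \Ib(1)$.

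\begin{lem} \label{lem:induced}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item The representation $I$ has exactly one generic constituent. It is the unique irreducible subrepresentation of $I$ and the unique irreducible quotient of $\Ib$. The representation with parameter $(\bigoplus W_i, 0)$ is the unique irreducible quotient of $I$.
\item If no pair is linked, then $I \simeq \Ib$ is irreducible. If the $W_i$ are distinct and exactly one pair is linked, then $I$ and $\Ib$ have length two.
\item If the Weil group representation of $r$ has constituents $W_i$, then $\pi_{\mathrm{sm}}(r)$ embeds in $I$.
\item There are $\mcO(\Psi)[G]$-linear maps $u : \mcIb \to \mcI$ and $v : \mcI \to \mcIb$ whose composite is multiplication by $\prod (z_i - z_j)$ times a function not vanishing at $1$. The product is over the linked pairs.
\end{enumerate}
\end{lem}
\begin{proof}
For (a) and (b) see~\cite{Zel, JS}, and for (c) see~\cite[\S4.3]{EH}. For supercuspidal $\pi$ and $\pi'$, the standard intertwining operator $\pi \times \pi' \to \pi' \times \pi$, divided by $L(0, \pi \times \pi'^\vee)$, is regular in the unramified twists. By~\cite{Sha}, its composite with the corresponding operator in the other direction is a unit times $L(1,\pi \times \pi'^\vee)^{-1} L(1, \pi' \times \pi^\vee)^{-1}$. This function vanishes exactly where $\pi \simeq \pi' \otimes |\det|^{\pm 1}$, and to first order. Reversing the order of the $s$ factors by adjacent transpositions gives (d).
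\end{proof}

\subsection{Deformation rings}
Fix $\overline{r}$, with universal lifting ring $R^\square$, and let $\X$ be the rigid generic fibre of $R^\square$. Kisin's quotients $R^{\lambda,\tau,*}$ are reduced and $\mcO$-flat. Their generic fibres $\X^{\lambda,\tau,*}$ are equidimensional of dimension $b$, and are smooth for $* = \crs$~\cite{Kis08}.

\begin{lem} \label{lem:kisin}
Let $r \in \X^{\lambda,\tau,\sst}$. Consider a family of triples $(W,N,\Fil)$ over a rigid space $S$, with constant action of inertia, whose fibre at $s_0$ is the triple of $r$. Near $s_0$, this family is induced pointwise by a morphism $S \to \X^{\lambda,\tau,\sst}$ sending $s_0$ to $r$.
\end{lem}
\begin{proof}
By~\cite[\S2.5 and \S3.3]{Kis08}, the space $\X^{\lambda,\tau,\sst}$ carries a family of triples, and its bundle of frames is smooth over the space of all triples of this type and weight. A smooth morphism has a local section through a given point.
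\end{proof}

Recall from~\cite[\S1.4]{BLGGT} that a potentially crystalline representation is \emph{potentially diagonalizable} if, over some finite extension of $F$, it lies on the same irreducible component of a crystalline lifting ring as a sum of characters. This does not depend on the choice of a lattice. We need the following statement, about which the introduction of~\cite{BLGGT} asks. Its proof is unrelated to the rest of the argument and is postponed to \S\ref{sec:pd}.

\begin{pro} \label{pro:pd}
Every potentially crystalline representation of $G_F$ is potentially diagonalizable.
\end{pro}

\subsection{Patched modules}
Let $R'$ be a reduced, flat, equidimensional, complete local noetherian $\mcO$-algebra, with generic fibre $\X'$. Put $R_\infty = R^\square \hot R'$ and $\X_\infty = \X \times \X'$. A point $y \in \X_\infty$ determines a Galois representation $r_y$. Let $M_\infty$ be a finitely generated $R_\infty[[K]]$-module with a compatible $R_\infty$-linear action of $G$. Put $\Pi_\infty = \Hom^{\mathrm{cont}}_{\mcO}(M_\infty, E)$ and $\Pi_y = \Pi_\infty[\mathfrak{m}_y]$. The latter is an admissible unitary Banach representation. For a finite $\mcO$-module $\sigma$ with a continuous action of $K$, put $M_\infty(\sigma) = M_\infty \otimes_{\mcO[[K]]} \sigma$. When $\sigma$ is a lattice in $\sigma^*(\tau) \otimes V_\lambda$, we denote this module by $M^{\lambda,\tau,*}$.

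\begin{dfn} \label{def:patched}
We call $M_\infty$ a \emph{patched module} if it has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item There is a local map $S_\infty \to R_\infty$ from a power series ring over $\mcO$ such that $M_\infty$ is finite projective over $S_\infty[[K]]$.
\item The action of $R_\infty$ on $M^{\lambda,\tau,*}$ factors through $R_\infty^{\lambda,\tau,*} = R^{\lambda,\tau,*} \hot R'$. The Bernstein centre acts on the fibre of $M^{\lambda,\tau,\crs}$ at $y$ by the character through which it acts on $\pi_{\mathrm{sm}}(r_y)$.
\item For all $\lambda$ and $\tau$, the support of $M^{\lambda,\tau,\crs}$ is all of $\Spec R_\infty^{\lambda,\tau,\crs}$.
\end{enumerate}
It is \emph{minimal} if, in addition, $R'[1/p]$ is regular, $M^{\lambda,\tau,\crs}[1/p]$ is locally free of rank one over $R_\infty^{\lambda,\tau,\crs}[1/p]$, and $M^{\lambda,\tau,\sst}$ has rank at most one at each generic point of $\Spec R_\infty^{\lambda,\tau,\sst}$.
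\end{dfn}

\begin{pro} \label{pro:exists}
If $p \nmid 2n$, then every $\overline{r}$ has a minimal patched module.
\end{pro}
\begin{proof}
Take the module of~\cite[\S2]{CEG}. The potentially diagonalizable lift that it requires exists by~\cite[Theorem~6.4.4]{EG23}. Property (P1) is proved in~\cite[\S2]{CEG}. Property (P2) and minimality are proved in~\cite[\S4]{CEG} and, for $\sigma^{\sst}(\tau)$, in~\cite{Pyv}, on the supports of the modules concerned. These supports are unions of irreducible components. A component of $\Spec R_\infty^{\lambda,\tau,\crs}$ whose factors at the places above $p$ are potentially diagonalizable lies in the support by~\cite[Theorem~A.4.1]{BLGG}; see the proof of~\cite[Corollary~5.4]{CEG}. So (P3) follows from Proposition~\ref{pro:pd}.
\end{proof}

A finitely generated smooth representation $Q$ of $G$ has a presentation $\cind_K^G \sigma_1 \to \cind_K^G \sigma_0 \to Q \to 0$ with $\sigma_0$ and $\sigma_1$ finite-dimensional. Apply $M_\infty(-)[1/p]$ to lattices in $\sigma_i \otimes V_\lambda$ and take the cokernel. This defines a finitely generated $R_\infty[1/p]$-module $M_\lambda(Q)$, right exact in $Q$, such that
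\begin{equation} \label{equ:fibres}
(M_\lambda(Q)/J)^* = \Hom_G(Q \otimes V_\lambda, \Pi_\infty[J])
\end{equation}
for every ideal $J$ of finite codimension. In particular, the set of $y$ with $\Hom_G(Q \otimes V_\lambda,\Pi_y) \neq 0$ is Zariski closed. We regard $M_\lambda(\mcI)$ and $M_\lambda(\mcIb)$ as coherent sheaves on $\X_\infty \times \Psi$.

\section{Filtered deformations of de Rham representations} \label{sec:def}
\subsection{Good points}
Call a representation $W$ of the Weil group \emph{cyclic} if it is a direct sum of blocks $W' \otimes J_m$, where the $W'$ are absolutely irreducible and pairwise distinct, and $J_m$ is unramified with Frobenius acting by a unipotent Jordan block of size $m$. Order the blocks by non-decreasing slope. The standard bases of the $J_m$ then give a decomposition $W = W_1 \oplus \dots \oplus W_s$ of vector spaces. The subspaces $\Fil_i W = W_1 \oplus \dots \oplus W_i$ form a composition series, and we use the notation of \S\ref{sec:induced} for its graded pieces $W_i$. This series is stable under any monodromy operator $N$, since $N$ lowers slopes.

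Let $D$ be a de Rham $(\varphi,\Gamma)$-module of dominant weight $\lambda$ for which $W$ is cyclic. The subspaces $\Fil_i W$ define saturated submodules $\Fil_i D$. Let $\mathfrak{q} \subseteq \End(D)$ be the $(\varphi,\Gamma)$-module of those endomorphisms that preserve each $\Fil_i D$ and act on each graded piece by an element of the Robba ring. Its rank is $s + \dim N_P$.

\begin{dfn}
We say that $D$ is \emph{good} if $W$ is cyclic, each Hodge flag lies in the open orbit of the stabilizer of $\Fil_\bullet W$, and $H^2(\mathfrak{q}) = 0$. A Galois representation $r$ is good if $D_{\mathrm{rig}}(r)$ is.
\end{dfn}

The second condition says that $\gr_i D$ has the weights $h_{\kappa,j}(\lambda)$ with $m_{i-1} < j \leq m_i$. We stress that linked pairs are allowed and that $N$ is arbitrary.

\begin{lem} \label{lem:general}
Fix $\lambda$ and $(W,N)$, with $W$ cyclic. Then $D$ is good for all Hodge flags in a dense Zariski open set.
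\end{lem}
\begin{proof}
Fix one embedding $\kappa$. A Hodge flag in the open orbit is uniquely of the form $g\mathcal{H}$, where $g$ is block upper unipotent and $\mathcal{H}$ is a direct sum of filtrations on the $W_i$, with the weights just described. For $\xi \in \End(W)$, let $\mathrm{Tr}(\xi) \in E^s$ be the vector of traces of the diagonal blocks.

The dual of $\mathfrak{q}$ is $\End(D)/\mathfrak{q}^\perp$, where $\mathfrak{q}^\perp$ consists of the endomorphisms that preserve the filtration and have trace zero on each graded piece. By Tate duality, a non-zero class in $H^2(\mathfrak{q})^*$ gives a non-zero Weil-invariant element of $(\End(W)/\mathfrak{q}^\perp)(1)$ that lies in the first step of the Hodge filtration of $\End(W)/\mathfrak{q}^\perp$. All slopes of $\mathfrak{q}^\perp(1)$ are negative, so this element lifts to some $\xi \neq 0$ in $\Xi = \Hom_{W_F}(W,W(1))$. Modulo $\mathfrak{q}^\perp$, the endomorphism $g^{-1} \xi g$ lies in the nilradical of the stabilizer of $\mathcal{H}$. Hence $\mathrm{Tr}(g^{-1} \xi g) = 0$.

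It therefore suffices to show that the linear map $\xi \mapsto \mathrm{Tr}(g^{-1}\xi g)$ on $\Xi$ is injective for general $g$. It is zero for $g = 1$, since $\xi$ is strictly block lower triangular. Its derivative at $g = 1$ in a direction $\nu$ is
$$ \xi \longmapsto \mathrm{Tr}([\xi,\nu]) = \sum_{i<j} \mathrm{tr}(\xi_{ji}\nu_{ij}) (e_j - e_i),$$
and it is enough to find one $\nu$ for which this is injective. Let $\Lambda$ be the set of linked pairs $(i,j)$ in which $i$ is the last index of its block. For such a pair, $\xi_{ji}$ is a scalar multiple of a fixed isomorphism $\iota_{ji} : W_i \to W_j(1)$. These scalars determine $\xi$, because each block is generated by its last summand. Each $j$ occurs in at most one pair $(i,j) \in \Lambda$, so the corresponding vectors $e_j - e_i$ are linearly independent. We may thus take $\nu_{ij} = \iota_{ji}^{-1}$ for $(i,j) \in \Lambda$, and $\nu_{ij} = 0$ otherwise.
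\end{proof}

\begin{lem} \label{lem:good.points}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item Every neighbourhood of a point of $\X^{\lambda,\tau,\sst}$ contains a good point.
\item Let $r$ be de Rham of weight $\lambda$. There is a good potentially crystalline representation of weight $\lambda$ whose Weil group representation has the same constituents as that of $r$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The unipotent part of Frobenius lies in the automorphism group of $(W,N)^{F\text{-ss}}$, which is connected. Choose a Borel subgroup containing it and a maximal torus of that subgroup. Multiplying Frobenius by elements of this torus twists the indecomposable summands of $(W,N)^{F\text{-ss}}$ by independent unramified characters. For a general element the constituents of $W$ become distinct, so $W$ becomes cyclic. Now move the Hodge flags, and apply Lemmas~\ref{lem:general} and~\ref{lem:kisin}.

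(b) The slope filtration of $\mathrm{WD}(r)$ is stable under $N$. By weak admissibility, the Newton polygon lies on or above the Hodge polygon at each of its own vertices, hence everywhere by convexity, and the endpoints agree. Let $W$ be the cyclic representation with the given constituents, and put $N = 0$. It has finitely many subrepresentations. For general Hodge flags, each one, of dimension $m$ say, receives the $m$ smallest weights at every $\kappa$. The inequality between the polygons then gives weak admissibility. Apply Lemma~\ref{lem:general}.
\end{proof}

\subsection{A smooth deformation space}
Fix a good $r \in \X$ of weight $\lambda$ and type $\tau$, and put $D = D_{\mathrm{rig}}(r)$. Let $\mcZ$ and $\mcW$ be the rigid spaces of continuous characters of $(F^\times)^s$ and $(\mcO_F^\times)^s$. The space $\mcW$ is smooth of dimension $ds$, and $\Psi$ is the fibre of $\mcZ \to \mcW$ over $1$. Let $\Delta$ be the set of simple roots that are not roots of $L$. An element $\alpha \in \Delta$ is given by an embedding $\kappa$ and an index $i < s$. The weight $s_\alpha \cdot \lambda$ is $L$-dominant, and is obtained from $\lambda$ by exchanging $h_{\kappa,m_i}$ and $h_{\kappa,m_i+1}$.

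\begin{dfn} \label{def:shape}
Let $\mu$ be an $L$-dominant weight. A point $(y,\delta) \in \X \times \mcZ$ has \emph{shape $\mu$} if $D_{\mathrm{rig}}(r_y)$ has a filtration by saturated submodules such that, for each $i$, the module $\gr_i \otimes\, \delta_i^{-1}$ is de Rham, with Weil--Deligne representation $W_i$ and weights $h_{\kappa,j}(\mu)$ for $m_{i-1} < j \leq m_i$.

Given a constant $C$, the point $(y,\delta)$ is \emph{$C$-regular} if $\delta$ is unitary and $\delta = \eta\psi$, where $\psi$ is unramified and $\eta_i = \prod_\kappa \kappa^{k_{\kappa,i}}$ for integers satisfying $k_{\kappa,i} - k_{\kappa,i+1} > C$.
\end{dfn}

For every $C$, the restrictions of such $\eta$ are Zariski dense in every connected affinoid neighbourhood of $1$ in $\mcW$.

\begin{pro} \label{pro:smooth}
There is an affinoid neighbourhood $\mcU$ of $(r,1)$ in $\X \times \mcZ$ with the following properties.
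\begin{enumerate}[label=(\alph*)]
\item The points of $\mcU$ of shape $\lambda$ are the points of a smooth connected closed subspace $Y$ of dimension $b + ds$.
\item No point of $\mcU$ has shape $s_\alpha \cdot \lambda$ with $\alpha \in \Delta$.
\item For every $C$, the $C$-regular points are Zariski dense in every connected affinoid neighbourhood of $(r,1)$ in $Y$.
\end{enumerate}
\end{pro}
\begin{proof}
We shrink $\mcU$ freely. Let $\mathcal{F}_i$ be the product over $\kappa$ of the flag varieties of $W_i$. Berger's construction~\cite{Ber} modifies a fixed $(\varphi,\Gamma)$-module along the zeros of $t$, by lattices read off from the Hodge flags. Applied to the universal flags, it gives a family $\mathcal{D}_i$ over $\mathcal{F}_i$. Its fibres $\mathcal{D}_i(f)$ are the de Rham modules with Weil--Deligne representation $W_i$ and the same weights as $\gr_i D$.

\emph{Construction.} We define closed subspaces $\mcU = Y_0 \supseteq Y_1 \supseteq \dots \supseteq Y_s = Y$, and on $Y_i$ a quotient $\mathcal{D}^{(i)}$ of the universal $(\varphi,\Gamma)$-module with fibre $D/\Fil_i D$ at $(r,1)$. Suppose $Y_{i-1}$ has been defined. On $Y_{i-1} \times \mathcal{F}_i$, the cohomology of $\Hom(\mathcal{D}_i \otimes \delta_i, \mathcal{D}^{(i-1)})$ is computed locally by a complex $C^0 \to C^1 \to C^2$ of vector bundles, compatibly with base change~\cite[\S4.4]{KPX}. The minors of $C^0 \to C^1$ of size $\operatorname{rank} C^0$ define a closed subspace $Y_i$, whose points are those where a non-zero morphism exists.

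Consider the fibre of $Y_i$ over $(r,1)$. As $W$ is cyclic, every map $W_i \to W/\Fil_{i-1}W$ is a multiple of the inclusion. If the inclusion respects Hodge filtrations, then $f$ is the flag of $\gr_i D$, since the two filtrations have the same jumps. So the fibre is a single point, at which the space of morphisms is a line. Near that point we may take $C^0$ of rank one, and $Y_i$ is the locus where the inclusion of $\gr_i D$ lifts. The same argument over the dual numbers shows that the fibre is reduced.

The map $Y_i \to Y_{i-1}$ is proper, so it becomes a closed immersion after shrinking $\mcU$. On $Y_i$ we have a universal morphism $\mathcal{D}_i \otimes \delta_i \to \mathcal{D}^{(i-1)}$. Its dual is surjective at $(r,1)$, hence over a neighbourhood: by the action of $\varphi$, this need only be checked on one closed annulus. Let $\mathcal{D}^{(i)}$ be its cokernel.

By induction on $i$, the points of $Y$ are exactly the points of shape $\lambda$. Likewise, a deformation of $(r,1)$ over an artinian ring $A$ lies in $Y(A)$ exactly when $\Fil_\bullet D$ deforms with graded pieces $\mathcal{D}_i(f_i) \otimes \delta_i$, for some $f_i \in \mathcal{F}_i(A)$. The filtration and the $f_i$ are then unique.

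\emph{Smoothness.} Let $A' \to A$ be a small extension, take a point of $Y(A)$, and lift the $f_i$ arbitrarily. Consider the problem of lifting the filtered $(\varphi,\Gamma)$-module so that its graded pieces are twists of the $\mathcal{D}_i(f_i)$ by modules of rank one. In a basis adapted to the filtration, we are lifting block triangular matrices for $\varphi$ and $\Gamma$ whose diagonal blocks are prescribed up to scalars. The obstruction therefore lies in $H^2(\mathfrak{q}) = 0$. Modules of rank one come from characters~\cite[\S6.2]{KPX}, and artinian deformations of an \'etale module are \'etale. Hence the point lifts, and $Y$ is smooth over $\prod_i \mathcal{F}_i$ at $(r,1)$. By the Euler characteristic formula, the relative dimension is
$$ n^2 - \dim H^0(\mathfrak{q}) + \dim H^1(\mathfrak{q}) = n^2 + d(s + \dim N_P).$$
Adding $\dim \prod_i \mathcal{F}_i = d\sum_i n_i(n_i-1)/2$ gives $b + ds$. This proves (a).

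\emph{Other shapes.} Let $\alpha \in \Delta$ be given by $(\kappa,i)$. A point of shape $s_\alpha \cdot \lambda$ lies in $Y_{i-1}$. Repeat the $i$-th step of the construction with the weight $h_{\kappa,m_i}$ of $\mathcal{D}_i$ replaced by $h_{\kappa,m_i+1}$. This weight exceeds all $\kappa$-weights of $\gr_i D$, so the inclusion of $W_i$ never respects the Hodge filtrations. The fibre over $(r,1)$ is now empty, and properness gives (b).

\emph{Density.} Let $(y,\psi)$ lie in the fibre of $Y \to \mcW$ over $1$. Then $y \in \X^{\lambda,\tau,\sst}$ by \S\ref{sec:wd}, and $y$ determines $\psi$ up to finitely many choices. So this fibre has dimension at most $b$. We can therefore choose a map $Y \to \mcW \times \mathbb{A}^b$ over $\mcW$ that is quasi-finite at $(r,1)$. It makes arbitrarily small connected neighbourhoods of $(r,1)$ finite over polydiscs of the same dimension. Under such a map the preimage of a Zariski dense set is Zariski dense, whence (c).
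\end{proof}

\section{Locally algebraic vectors in patched modules} \label{sec:lalg}
Let $M_\infty$ be a patched module. We keep the good representation $r$, choose a smooth point $x' \in \X'$, and put $x = (r,x')$. Definition~\ref{def:shape} applies to points of $\X_\infty \times \mcZ$ through the projection to $\X \times \mcZ$.

\subsection{Eigenvarieties}
Let $\Pi^{\mathrm{an}}$ be the space of $R_\infty$-analytic vectors of $\Pi_\infty$~\cite[\S3.1]{BHS}, let $J_P$ be Emerton's Jacquet functor~\cite{Em}, and let $\delta_P$ be the modulus character. For an $L$-dominant weight $\mu$, let $V^L_\mu$ be the algebraic representation of $L$ of highest weight $\mu$. We quote the construction of patched Bernstein eigenvarieties from~\cite[\S3.3]{BD}; for $P$ a Borel subgroup, see~\cite[\S3]{BHS}.

\begin{pro} \label{pro:eigenvariety}
There is a coherent sheaf $\mcM_\mu$ on $\X_\infty \times \mcZ$ with the following properties.
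\begin{enumerate}[label=(\alph*)]
\item For every artinian closed subspace $\mathrm{Sp}\,A$, with $L$ acting on $A$ by the universal character,
$$ (\mcM_\mu \otimes A)^* = \Hom_{R_\infty[L]}\big(\pi_L \delta_P^{1/2} \otimes V_\mu^L \otimes A, \, J_P(\Pi^{\mathrm{an}})\big).$$
\item Each point of $\supp \mcM_\mu$ has arbitrarily small affinoid neighbourhoods in the support that are finite over an affinoid open $\Omega \subseteq (\mathrm{Spf}\,S_\infty)^{\mathrm{rig}} \times \mcW$, and on which the sections of $\mcM_\mu$ form a projective $\mcO(\Omega)$-module.
\end{enumerate}
\end{pro}

The construction and these two properties use only (P1). We have pulled back the sheaf of~\cite{BD} along a finite \'etale cover, so that twists of $\pi_L$ are parametrized by $\mcZ$. If $\eta$ is an algebraic character of $L$, then $\mcM_{\mu+\eta}$ is the translate of $\mcM_\mu$ by $\eta$; this reduces the statement to the case of dominant $\mu$ treated there. By (b), the sheaf $\mcM_\mu$ is Cohen--Macaulay and flat over $\mcW$. Moreover, the $C$-regular points are Zariski dense in small neighbourhoods of $(x,1)$ in its support.

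\begin{lem} \label{lem:bgg}
Let $\mu$ be dominant. Suppose that $(y,\psi) \in \X_\infty \times \Psi$ is not in the support of $\mcM_{s_\alpha \cdot \mu}$ for any $\alpha \in \Delta$. Then $\mcM_\mu|_{\X_\infty \times \Psi}$ and $M_\mu(\mcIb)$ have isomorphic completed stalks at $(y,\psi)$.
\end{lem}
\begin{proof}
Let $\mathrm{Sp}\,A \subset \X_\infty \times \Psi$ be artinian and supported at $(y,\psi)$. Let $\mathfrak{g}$ be the Lie algebra of $G$ and let $\mathrm{M}(\mu)$ be the generalized Verma module induced from $V^L_\mu$. By~\cite[Theorem~3.5.6]{Em}, the space in Proposition~\ref{pro:eigenvariety}(a) is the space of $R_\infty$-linear $(\mathfrak{g},P)$-maps
$$ \mathrm{M}(\mu) \otimes C_c^\infty(N_P, \pi_L \delta_P^{-1/2} \otimes A) \longrightarrow \Pi^{\mathrm{an}}.$$
There is an exact sequence $\bigoplus_{\alpha \in \Delta} \mathrm{M}(s_\alpha \cdot \mu) \to \mathrm{M}(\mu) \to V_\mu \to 0$. By hypothesis, every map as above factors through $V_\mu$, and so takes values in the $V_\mu$-locally algebraic vectors. On these, $J_P$ is computed by the usual Jacquet module~\cite[\S4.3]{Em}. The second adjunction and~\eqref{equ:fibres} identify the space with $(M_\mu(\mcIb) \otimes A)^*$, naturally in $A$.
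\end{proof}

\begin{lem} \label{lem:regular.points}
Let $\mu$ be $L$-dominant. If $C$ is large enough, the following hold for every $C$-regular point $(y,\eta\psi) \in \X_\infty \times \mcZ$.
\begin{enumerate}[label=(\alph*)]
\item The weight $\mu + \eta$ is dominant, and the slopes of the $W_i \psi_i$ increase by more than one at each step. In particular $\Ib(\psi)$ is irreducible.
\item Lemma~\ref{lem:bgg} applies to $\mu + \eta$ and $(y,\psi)$.
\item The point lies in $\supp \mcM_\mu$ if and only if it has shape $\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) holds because $\eta\psi$ is unitary.

Let $\alpha \in \Delta$ be given by $(\kappa,i)$, and put $z = \diag(\varpi 1_{m_i}, 1_{n-m_i})$. Since $\Pi_y$ is unitary, the eigenvalues of $z$ on $J_P(\Pi_y^{\mathrm{an}})$ have absolute value bounded independently of $y$~\cite[\S4.4]{Em}. The absolute value of the scalar by which $z$ acts on $\pi_L \psi \otimes V^L_{\mu+\eta}$ does not depend on the point. Replacing $\mu + \eta$ by $s_\alpha \cdot (\mu+\eta)$ divides this scalar by $\kappa(\varpi)^{\langle \mu+\eta,\alpha^\vee \rangle + 1}$, which violates the bound for large $C$. This gives (b).

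By (b), the point lies in $\supp \mcM_\mu$ if and only if $\Ib(\psi) \otimes V_{\mu+\eta}$ embeds in $\Pi_y$. By (P2) and (P3), this happens if and only if $r_y$ is potentially crystalline of weight $\mu+\eta$ with Weil--Deligne representation $\bigoplus W_i\psi_i$. A point of shape $\mu$ has this property: it is de Rham by \S\ref{sec:wd}, and $N = 0$ by (a). Conversely, suppose $r_y$ has this property. The Newton number of $\bigoplus_{j \leq i} W_j \psi_j$ differs from the sum of the $m_i$ smallest weights at all embeddings by an amount independent of the point. If this subobject received any other weight, its Hodge number would exceed its Newton number once $C$ is large. So these subobjects define a filtration of shape $\mu$.
\end{proof}

\subsection{Level raising and multiplicity one}

\begin{thm} \label{thm:key}
For every point $(y,\psi) \in \X_\infty \times \Psi$ of shape $\lambda$ that is close enough to $(x,1)$, we have
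$$ \Hom_G(\Ib(\psi) \otimes V_\lambda, \Pi_y) \neq 0.$$
If $M_\infty$ is minimal, this space is one-dimensional.
\end{thm}
\begin{proof}
Choose $C$ so that Lemma~\ref{lem:regular.points} holds for $\lambda$ and for all $s_\alpha \cdot \lambda$. If $(x,1)$ were in the support of $\mcM_{s_\alpha \cdot \lambda}$, it would be a limit of $C$-regular points of that support. These have shape $s_\alpha \cdot \lambda$, contradicting Proposition~\ref{pro:smooth}(b). So the sheaves $\mcM_{s_\alpha \cdot \lambda}$ vanish near $(x,1)$. By Lemma~\ref{lem:bgg}, the space in the statement is dual to the fibre of $\mcM_\lambda$ at $(y,\psi)$.

Put $Y_\infty = Y \times \X'$. Near $(x,1)$, the closed subsets $\supp \mcM_\lambda$ and $Y_\infty$ have the same $C$-regular points, by Lemma~\ref{lem:regular.points}(c) and Proposition~\ref{pro:smooth}(a). Such points are dense in each of them. Hence the two subsets agree near $(x,1)$, which proves the first claim.

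Suppose that $M_\infty$ is minimal. Replace $Y_\infty$ by a small connected neighbourhood of $(x,1)$, and choose a $C$-regular point $(y,\eta\psi)$ in it. Choose a $K$-map $\sigma^{\crs}(\tau) \to \mcIb$ that is non-zero at $\psi$. The $W_i \psi_i$ are distinct, so the Bernstein centre surjects onto $\mcO(\Psi)/\mathfrak{m}_\psi^k$ for every $k$. As $\Ib(\psi)$ is irreducible, Nakayama's lemma shows that $\cind_K^G \sigma^{\crs}(\tau) \to \mcIb/\mathfrak{m}_\psi^k$ is surjective.

Let $\widehat{\mcM}$ be the completed stalk of $\mcM_\lambda$ at our point, and let $\mathfrak{w}$ be the ideal of its image in $\mcW$. By Lemma~\ref{lem:regular.points}(b) and the previous paragraph, $\widehat{\mcM}/\mathfrak{w}$ is a quotient of the completion of $M^{\lambda+\eta,\tau,\crs}[1/p]$ at $y$. That completion is free of rank one over a regular local ring of dimension $b + \dim \X'$. This number equals $\dim Y_\infty - ds$, which is the dimension of $\widehat{\mcM}/\mathfrak{w}$. So the quotient map is an isomorphism. Since $\mathfrak{w}$ is generated by an $\widehat{\mcM}$-regular sequence, $\widehat{\mcM}$ is itself free of rank one over a regular local ring.

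Thus $\mcM_\lambda$ has length one at the generic point of $Y_\infty$. Being Cohen--Macaulay, it has no embedded points, so it is a module over the reduced space $Y_\infty$. As $Y_\infty$ is smooth, the Auslander--Buchsbaum formula shows that $\mcM_\lambda$ is a line bundle on it.
\end{proof}

\begin{cor} \label{cor:support}
For every patched module and all $\lambda$ and $\tau$, the support of $M^{\lambda,\tau,\sst}$ is all of $\Spec R_\infty^{\lambda,\tau,\sst}$.
\end{cor}
\begin{proof}
The points $x = (r,x')$ with $r$ good and $x'$ smooth are Zariski dense, by Lemma~\ref{lem:good.points}(a). At such a point there is a non-zero map $\Ib \otimes V_\lambda \to \Pi_x$. The unique irreducible quotient of $\Ib$ is generic, so $\Ib$ is generated by a copy of $\sigma^{\sst}(\tau)$. Hence $\Hom_K(\sigma^{\sst}(\tau) \otimes V_\lambda, \Pi_x) \neq 0$.
\end{proof}

\subsection{Ihara's lemma at $p$}

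\begin{thm} \label{thm:ihara}
Suppose that $M_\infty$ is minimal and that $r$ is good and potentially crystalline. Then $I \otimes V_\lambda$ embeds in $\Pi_x$.
\end{thm}
\begin{proof}
Deform $W$ to a family $W_\psi$ over $\Psi$ by replacing the diagonal entries of its Jordan blocks by the coordinates $z_i$. Keep $N = 0$ and keep the Hodge flags. The flag $\Fil_\bullet W$ remains stable, with graded pieces $W_i\psi_i$. By Lemma~\ref{lem:kisin} we get a morphism $\psi \mapsto x_\psi = (r_\psi,x')$ from a small polydisc $\Psi_0$ around $1$ to $\X_\infty$, with $x_1 = x$.

Let $\mathcal{L}$ and $\overline{\mathcal{L}}$ be the pullbacks of $M_\lambda(\mcI)$ and $M_\lambda(\mc\Ib)$ along $\psi \mapsto (x_\psi,\psi)$. Their fibres are dual to
$$ \Hom_G(I(\psi) \otimes V_\lambda, \Pi_{x_\psi}) \quad \text{and} \quad \Hom_G(\Ib(\psi) \otimes V_\lambda, \Pi_{x_\psi}).$$
The points $(x_\psi,\psi)$ have shape $\lambda$, so $\overline{\mathcal{L}}$ is a line bundle by Theorem~\ref{thm:key}. The sheaf $\mathcal{L}$ has full support, as $I(\psi) \simeq \Ib(\psi)$ for general $\psi$. By Lemma~\ref{lem:induced}(a), the representation $I(\psi)$ is generated by a copy of $\sigma^{\crs}(\tau)$. Minimality then shows that the fibres of $\mathcal{L}$ have dimension at most one. So $\mathcal{L}$ is also a line bundle.

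Trivialize both. The maps $u$ and $v$ of Lemma~\ref{lem:induced}(d) induce functions $c_u$ and $c_v$, which in the local ring of $\Psi_0$ at $1$ satisfy
\begin{equation} \label{equ:product}
c_u c_v = (\text{unit}) \cdot \prod_{(i,j) \text{ linked}} (z_i - z_j).
\end{equation}

We claim that $c_v$ vanishes on the hyperplane $z_i = z_j$ for each linked pair $(i,j)$. Take a general $\psi$ on this hyperplane, close to $1$. The representations $W_k\psi_k$ are distinct, and $(i,j)$ is their only linked pair. So $\Ib(\psi)$ has length two, with a generic quotient $\pi^{\mathrm{gen}}$ and a non-generic subrepresentation $\pi^0$ that contains $\sigma^{\crs}(\tau)$. Moreover $W_\psi$ carries a monodromy operator $N \neq 0$, from its $j$-th to its $i$-th summand.

Apply Lemma~\ref{lem:kisin} to the family $(W_\psi, aN)$, with $a$ in a small disc and with constant Hodge flags. We obtain a curve $a \mapsto y_a$ in $\X_\infty$ with $y_0 = x_\psi$. The points $(y_a,\psi)$ have shape $\lambda$, so Theorem~\ref{thm:key} provides non-zero maps $\Ib(\psi) \otimes V_\lambda \to \Pi_{y_a}$. For $a \neq 0$ the point $y_a$ is not potentially crystalline, and by (P2) such a map kills $\pi^0 \otimes V_\lambda$. Thus $y_a$ lies in the support of $M_\lambda(\pi^{\mathrm{gen}})$ for $a \neq 0$, and hence also for $a = 0$.

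The space of maps $\Ib(\psi) \otimes V_\lambda \to \Pi_{x_\psi}$ is one-dimensional. We conclude that all of them factor through $\pi^{\mathrm{gen}} \otimes V_\lambda$. Since $\pi^{\mathrm{gen}}$ is not a quotient of $I(\psi)$, their composites with $v$ vanish. This proves the claim.

The elements $z_i - z_j$ in~\eqref{equ:product} are pairwise non-associate primes of a regular local ring. By the claim their product divides $c_v$, so $c_u$ is a unit. Hence there is a map $\phi : I \otimes V_\lambda \to \Pi_x$ whose composite with the fibre of $u$ at $1$ is non-zero. Every non-zero quotient of $\Ib$ has a generic constituent, so $\phi$ does not kill the generic constituent of $I$. That constituent is the socle of $I$, and $\phi$ is injective.
\end{proof}

\section{Proofs of the main theorems} \label{sec:proofs}
\subsection{Invariant norms} \label{sec:norms}
\begin{proof}[Proof of Theorem~\ref{thm:bs}]
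Form $I$ from the constituents of the Weil group representation of $r$. By Lemma~\ref{lem:induced}(c), it suffices to treat $I \otimes V_\lambda$. (The order of constituents of equal slope does not affect $I$.) By Lemma~\ref{lem:good.points}(b), we may replace $r$ by a good potentially crystalline representation. If $p \nmid n$, then Proposition~\ref{pro:exists} and Theorem~\ref{thm:ihara} embed $I \otimes V_\lambda$ in the admissible unitary representation $\Pi_x$.

Suppose $p \mid n$. Let $\chi$ be a crystalline character whose weights and slope are much larger than those of $r$. Let $I'$ and $\lambda'$ be attached to $r \oplus \chi$. As $p \nmid n+1$, the representation $I' \otimes V_{\lambda'}$ of $\GL_{n+1}(F)$ has an invariant norm. Let $N'$ be the unipotent radical of the upper parabolic subgroup of type $(n,1)$, and put $N_0 = N'(\mcO_F)$. The monoid $G^+ = G \cap M_n(\mcO_F)$ acts on $(I' \otimes V_{\lambda'})^{N_0}$ by
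$$ T_g w = \sum_{\nu \in N_0/gN_0g^{-1}} \nu g w,$$
and $\|T_g w\| \leq \|w\|$.

The normalized Jacquet module of $I'$ has $I \otimes |\det|^{1/2}$ as a direct summand, namely the part on which $\GL_1(F)$ acts by the new character. On the Jacquet module, $T_g$ induces $|\det g|^{-1/2}$ times the normalized action of $g$. Also $V_{\lambda'}^{N'} = V_\lambda$. Casselman's canonical lifting (see~\cite[\S4.3]{Em}) therefore gives an injection $I \otimes V_\lambda \to (I' \otimes V_{\lambda'})^{N_0}$ that intertwines $g$ with $T_g$. Restrict the norm to $I \otimes V_\lambda$. The central character of this representation is unitary, since $\det r$ is, and $G = \varpi^{\mathbb{Z}} G^+$. So no element of $G$ increases the norm, and the norm is invariant.
\end{proof}

\subsection{Multiplicities} \label{sec:mult}
\begin{proof}[Proof of Theorem~\ref{thm:bm}]
The deduction from full support follows~\cite{Kis09, GK, EG14}. Take a minimal patched module. By (P1), (P3) and Corollary~\ref{cor:support}, the module $M^{\lambda,\tau,*}$ is $\mcO$-flat and free of rank one at every generic point of $\Spec R_\infty^{\lambda,\tau,*}$. Computing multiplicities of modules in dimension $b + \dim (R' \otimes \F)$, we get from~\cite[\S1.3]{Kis09} that
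$$ e(M^{\lambda,\tau,*} \otimes \F) = e(R^{\lambda,\tau,*} \otimes \F) \, e(R' \otimes \F).$$
The functor $M_\infty(-)$ is exact by (P1). So the asserted formula holds with the non-negative rational numbers $\mu_\sigma(\overline{r}) = e(M_\infty(\sigma))/e(R' \otimes \F)$. The reductions of the $V_\lambda$ generate the Grothendieck group of mod $p$ representations of $K$. The formula for $* = \crs$ and trivial $\tau$ thus shows that the $\mu_\sigma(\overline{r})$ are integers.
\end{proof}

\subsection{Automorphy} \label{sec:global}
\begin{proof}[Proof of Theorem~\ref{thm:alt}]
By soluble base change and descent~\cite[\S2.2]{BLGGT}, we may assume that $\widetilde{F}$ is unramified at all finite places over its maximal totally real subfield $\widetilde{F}^+$, and that $4$ divides $[\widetilde{F}^+:\Q]$. We may also assume that there is a finite set $S$ of places of $\widetilde{F}^+$, all split in $\widetilde{F}$, which contains the places above $p$, at least one other place, and all places where $\rho$ or the given automorphic representation ramifies. We work on the definite unitary group that is quasi-split at all finite places. For $v \in S$ not above $p$, the lifts of $\overline{\rho}|_{G_{\widetilde{F}_v}}$ have bounded conductor. We take the level at $v$ so small that the generic representations attached to all of them have invariant vectors, and so that the tame level is neat.

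Let $\mathbb{M}$ be the module patched at all places above $p$ in~\cite[\S3.2]{BHS}. The required adequacy holds because $p > 2(n+1)$. This module lives over a power series ring over the completed tensor product of the reduced $\mcO$-flat lifting rings at the places of $S$. The representation $\rho$ defines a point whose Banach fibre is the $\rho$-eigenspace in completed cohomology. Given $(\lambda_v,\tau_v,*_v)$ for each $v \mid p$, we claim that the module obtained by evaluating $\mathbb{M}$ on these types has full support over the corresponding quotient ring.

Suppose first that all $*_v = \crs$. Some Serre weight occurs in $\mathbb{M}$, so $\overline{\rho}$ has an automorphic lift that is crystalline above $p$. This lift is potentially diagonalizable by Proposition~\ref{pro:pd}. The same proposition allows us to apply~\cite[Theorem~4.4.1]{BLGGT}, which produces an automorphic lift lying on any prescribed component at each place of $S$. Such a lift is a smooth point of each of the local rings, by~\cite[\S\S1.3--1.4]{BLGGT}. The support is a union of components, so it is everything.

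Now fix types at all places above $p$ except one place $v$. The result is a module with an action of $\GL_n(\widetilde{F}_v)$, and we let $R'$ collect the rings at the other places and the patching variables. It satisfies (P1) by~\cite{BHS}. It satisfies (P2) by classical local-global compatibility, exactly as in~\cite[\S4]{CEG}. If the claim is known for these fixed types and all crystalline types at $v$, then (P3) holds. Corollary~\ref{cor:support} then gives the claim for all semistable types at $v$. The claim follows by induction on the number of places with $*_v = \sst$.

Apply the claim to the weights and types of $\rho$, with all $*_v = \sst$. The $\rho$-eigenspace in completed cohomology has non-zero locally algebraic vectors, so $\rho$ comes from an automorphic representation of the unitary group. Its base change to $\GL_n$ is cuspidal because $\rho$ is irreducible.
\end{proof}

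\section{Proof of Proposition~\ref{pro:pd}} \label{sec:pd}
We will join two crystalline representations with the same $\varphi$-module by a path of period matrices, ignoring the Galois action. The Galois action is then restored using Colmez's theorem~\cite{Col} that $\overline{\Q}_p$ is dense in $B_{\mathrm{dR}}^+$. The idea of varying the filtration on a fixed $\varphi$-module appears in~\cite{CF}. Our coordinates on period matrices are modelled on those for maps from $\mathbb{P}^1$ to a flag variety~\cite{FKMM}. In this section $U^-$, $T$ and $U^+$ denote the lower unipotent, diagonal and upper unipotent subgroups of $\GL_n$.

\subsection{Period rings with coefficients}
Put $B_e = B_{\mathrm{cris}}^{\varphi=1}$. For an affinoid $E$-algebra $A$, set
$$ R_A = \varinjlim_k\, (B_e \cap t^{-k}B_{\mathrm{dR}}^+) \hot_{\Q_p} A, \qquad B_A^+ = \varprojlim_k\, (B_{\mathrm{dR}}^+/t^k) \hot_{\Q_p} A,$$
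and put $B_A = B_A^+[1/t]$ and $R = R_E$. The ring $B_E$ is a product of copies of $B_{\mathrm{dR}}$. The \emph{degree} of a unit of $B_E$ is the sum of the $t$-adic valuations of its components. The scheme $\Spec R$ is the complement of finitely many points in the curve of Fargues and Fontaine attached to $E$ and $\mathbb{C}_p^\flat$. We use the following facts from~\cite{FF}. They pass from $E$ to $A$ because $-\hot_E A$ is exact on Banach spaces.

\begin{enumerate}[label=(F\arabic*)]
\item The sequence $0 \to A \to R_A \to B_A/B_A^+ \to 0$ is exact. More generally, $cR_A + B_A^+ = B_A$ for every $c \in B_E^\times$ of non-negative degree. This is the vanishing of $H^1$ for line bundles of non-negative degree.
\item The ring $R$ is a principal ideal domain. For a maximal ideal $\mathfrak{p}$, the field $C_{\mathfrak{p}} = R/\mathfrak{p}$ is an untilt of $\mathbb{C}_p^\flat$. It is therefore complete and algebraically closed, with value group $p^{\Q}$ and residue field $\overline{\F}_p$. Moreover $R_A/\mathfrak{p}R_A = C_{\mathfrak{p}} \hot_E A$.
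\end{enumerate}

\subsection{Period matrices}
It suffices to treat a crystalline representation $V$. Put $D = D_{\mathrm{cris}}(V)$, a free module over $F_0 \otimes E$, where $F_0$ is the maximal unramified subfield of $F$. Choose a basis in which $\varphi$ is lower triangular and the slopes along the diagonal are non-increasing. Then $(B_{\mathrm{cris}} \otimes_{F_0} D)^{\varphi=1} = \beta R^n$ for a lower triangular matrix $\beta \in \GL_n(B_{\mathrm{cris}} \otimes E)$. The degree of $\beta_{ii}$ is $-[E:\Q_p]$ times the $i$-th slope, so
\begin{equation} \label{equ:degrees}
\deg \beta_{11} \leq \dots \leq \deg \beta_{nn}.
\end{equation}
Let $a_{\kappa,1} \leq \dots \leq a_{\kappa,n}$ be the negatives of the Hodge--Tate weights of $V$. After a twist they lie in an interval $[0,k]$. Let $t^a$ be the diagonal matrix over $B_E^+$ whose $i$-th entry is $t^{a_{\kappa,i}}$ on the factor cut out by the idempotent of $F \otimes E$ belonging to $\kappa$.

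Let $F'/F$ be finite. A matrix $g \in \GL_n(F' \otimes E)$ defines a filtration on $F' \otimes_{F_0} D$, in which the $i$-th column of $g$ has weight $-a_{\kappa,i}$. For this filtration, $\Fil^0(B_{\mathrm{dR}} \otimes D) = g t^a (B_E^+)^n$. It is admissible if and only if
$$ \beta M \in g \, t^a \GL_n(B_E^+) \quad \text{for some } M \in \GL_n(R).$$
In that case the columns of $\beta M$ form a basis of the corresponding representation $V_g$ of $G_{F'}$.

\begin{lem} \label{lem:approx}
Let $A$ be an affinoid algebra that is an integral domain. Let $M \in \GL_n(R_A)$ and $g \in \GL_n(B_A^+)$ satisfy $\beta M \in g t^a \GL_n(B_A^+)$. There is a neighbourhood of $g$ in $M_n(B_A^+/t^k)$ with the following property. If $F'/F$ is finite and $g' \in \GL_n(F' \otimes A)$ lies in this neighbourhood, then every specialization $g'(z)$ is admissible. If one of the representations $V_{g'(z)}$ is potentially diagonalizable, then all of them are.
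\end{lem}
\begin{proof}
Consider the Banach $A$-modules $H = \beta R_A^n \cap (B_A^+)^n$ and $Q = (B_A^+)^n/t^a (B_A^+)^n$. Both come from $E$-Banach spaces by extension of scalars, and $G_F$ acts continuously on $H$. Let $\phi_g : H \to Q$ be multiplication by $g^{-1}$. By the hypothesis and (F1), it is surjective, and the columns of $\beta M$ form a basis of its kernel. Choose a continuous $A$-linear section $\varsigma$.

If $g'$ is close to $g$, then $\phi_{g'}\varsigma$ is invertible. The kernel of $\phi_{g'}$ is then free on the columns of
$$ \beta M' = \big(1 - \varsigma (\phi_{g'} \varsigma)^{-1} \phi_{g'}\big) \beta M,$$
and $M'$ is close to $M$. The element $\det M'/\det M$ lies in $R_A \cap B_A^+ = A$ and is close to $1$, so it is a unit. Hence $M' \in \GL_n(R_A)$ and $\beta M' \in g' t^a \GL_n(B_A^+)$. This proves admissibility.

The kernel of $\phi_{g'}$ is stable under $G_{F'}$. It gives a continuous representation $G_{F'} \to \GL_n(A)$ whose specializations are the $V_{g'(z)}$. After enlarging $F'$, this representation is trivial modulo $pA^\circ$. It then defines a map to $A$ from the lifting ring of the trivial representation. As $A$ is reduced, the map factors through the crystalline quotient with the given weights. Its kernel is prime, so all the $V_{g'(z)}$ lie on one irreducible component. Lying on a common component is an equivalence relation that is preserved by restriction~\cite[\S1.4]{BLGGT}, and the last claim follows.
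\end{proof}

\subsection{Paths of period matrices}
Let $X$ be the coordinate on the closed unit disc. By a \emph{path algebra} we mean the algebra $A$ of an affinoid over $E$ that contains $0$ and $1$ and is, geometrically, the complement in the closed unit disc of finitely many open discs. Such an algebra is an integral domain, and a finite intersection of such affinoids is of the same kind. Given elements $c_0$ and $c_1$ defined over $E$, their \emph{linear interpolation} is $(1-X)c_0 + Xc_1$.

\begin{lem} \label{lem:avoid}
Let $C'$ be $\mathbb{C}_p$, with any embedding of $E$, or one of the fields $C_{\mathfrak{p}}$. Let $c \in C'$ be non-zero. There is a path algebra $A$ such that $1 - X + cX$ is a unit of $C' \hot_E A$.
\end{lem}
\begin{proof}
We may assume that this polynomial has a root $z$ with $|z| \leq 1$. Then $z \neq 0,1$. Put $\epsilon = \min(|z|,|z-1|)$. The fields $\overline{E} \subseteq C'$ have the same value group and the same residue field, so there is $z' \in \overline{E}$ with $|z - z'| < \epsilon$. Remove the open discs of radius $\epsilon$ around the conjugates of $z'$. Their union contains $z$ but contains neither $0$ nor $1$.
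\end{proof}

\begin{lem} \label{lem:sl2}
Let $S_0,S_1 \in \SL_2(R)$ have upper left entries $f_0,f_1 \neq 0$ with $f_1/f_0 \in (B_E^+)^\times$. There are a path algebra $A$ and a matrix $S \in \SL_2(R_A)$ with $S(0) = S_0$ and $S(1) = S_1$, whose upper left entry lies in $f_0 (B_A^+)^\times$.
\end{lem}
\begin{proof}
Unipotent matrices can be interpolated linearly. So we may multiply $S_0$ and $S_1$ on the left by $U^-(R)$ and on the right by $U^+(R)$. Let $(f_i,g_i)$ be the first row of $S_i$. Adding $f_1$ to $g_1$ if necessary, we may assume $\theta = f_0g_1 - f_1g_0 \neq 0$. Let $(f,g)$ be the linear interpolation of these rows. Then $\theta = f(g_1 - g_0) - g(f_1 - f_0)$ lies in the ideal $(f,g)$.

Modulo a prime $\mathfrak{p}$ dividing $\theta$, the two rows are non-zero and proportional. Hence the image of the ideal $(f,g)$ is generated by $1 - X + cX$ for some non-zero $c \in C_{\mathfrak{p}}$. The image of $f/f_0$ modulo $t$ has the same form in each factor of $\mathbb{C}_p \otimes E$. By Lemma~\ref{lem:avoid}, we can choose $A$ so that these finitely many elements are units.

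Then $f/f_0 \in (B_A^+)^\times$. The ideal $(f,g)$ of $R_A$ contains $\theta$ and, by (F2), is coprime to each prime factor of $\theta$. So it is the unit ideal. Complete $(f,g)$ to a matrix in $\SL_2(R_A)$. Its values at $0$ and $1$ differ from $S_0$ and $S_1$ by left multiplication by $U^-(R)$.
\end{proof}

Let $\SL_2^{(i)} \subseteq \SL_n$ be the copy of $\SL_2$ in rows and columns $i$ and $i+1$. Say that $M \in \SL_n(R)$ is \emph{decomposable} if
\begin{equation} \label{equ:decomposition}
M = u^- S^{(n-1)} \cdots S^{(1)} u^+, \qquad u^\pm \in U^\pm(R), \quad S^{(i)} \in \SL_2^{(i)}(R).
\end{equation}
Over any ring, the $i$-th leading principal minor of such a product is the upper left entry of the $2 \times 2$ block of $S^{(i)}$.

\begin{lem} \label{lem:decomposable}
Let $M \in \SL_n(R)$ have non-zero leading principal minors. There are matrices $\gamma \in \diag(1,\SL_{n-1}(E))$, arbitrarily close to $1$, such that $M\gamma$ is decomposable.
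\end{lem}
\begin{proof}
We use induction on $n$, the case $n \leq 2$ being trivial. Let $(f,g_2,\dots,g_n)$ be the first row of $M$. For each of the finitely many primes dividing $f$, the tuples $(c_j) \in E^{n-2}$ for which this prime divides $g_2 + \sum_{j \geq 3} c_j g_j$ lie in a proper affine subspace. After adding small multiples of later columns to the second column, we may therefore assume that $f$ and $g_2$ are coprime and that the minors are still non-zero.

Choose $S^{(1)}$ with first row $(f,g_2)$. Clearing the rest of the first row, and then the first column, gives $M = u^- \diag(1,M') S^{(1)} u$. Here $u$ lies in the unipotent radical of the upper parabolic subgroup of type $(2,n-2)$, and the leading principal minors of $M'$ are among those of $M$.

Apply the inductive hypothesis to $M'$. The resulting $\gamma \in \diag(1,1,\SL_{n-2}(E))$ commutes with $S^{(1)}$ and normalizes the group containing $u$. The upper unipotent factor of $\diag(1,M')\gamma$ has zero $(1,2)$-entry. Such matrices form a subgroup normalized by $\SL_2^{(1)}$, so this factor can be moved past $S^{(1)}$.
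\end{proof}

For an affinoid algebra $A$, put $\Sigma(A) = U^-(B_A^+) \, t^a \, T(B_A^+) \, U^+(B_A^+)$.

\begin{pro} \label{pro:path}
Let $M_0, M_1 \in \SL_n(R)$ be decomposable, with $\beta M_0, \beta M_1 \in \Sigma(E)$. There are a path algebra $A$ and a matrix $M \in \SL_n(R_A)$ such that $M(0) = M_0$, $M(1) = M_1$ and $\beta M \in \Sigma(A)$.
\end{pro}
\begin{proof}
As $\beta$ is lower triangular, corresponding leading principal minors of $M_0$ and $M_1$ differ by units of $B_E^+$. Interpolate the factors $S^{(i)}$ of~\eqref{equ:decomposition} by Lemma~\ref{lem:sl2}, and interpolate the factors $u^\pm$ linearly. For the product $M$, the leading principal minors of $\beta M$ agree with those of $t^a$ up to units of $B_A^+$. Hence
$$ \beta M = v^- t^a h \, v^+, \qquad v^\pm \in U^\pm(B_A), \quad h \in T(B_A^+).$$
This factorization is unique, so $v^\pm(0)$ and $v^\pm(1)$ have entries in $B_E^+$. It remains to remove the poles of $v^\pm$ without changing the endpoints.

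Let $z \in B_A$ satisfy $z(0), z(1) \in B_E^+$, and let $c \in B_E^\times$ have non-negative degree. By (F1) there is $w \in R_A$ with $z + cw \in B_A^+$. Then $cw(0)$ and $cw(1)$ lie in $B_E^+$. Subtracting the linear interpolation of $w(0)$ and $w(1)$, we may assume $w(0) = w(1) = 0$.

For $i < j$, multiplying $M$ on the right by $1 + wE_{ij}$ adds $w$ to $v^+_{ij}$. For $i > j$, multiplying $M$ on the left by $1 + wE_{ij}$ adds $\beta_{ii}\beta_{jj}^{-1} w$ to $v^-_{ij}$, and $\beta_{ii}\beta_{jj}^{-1}$ has non-negative degree by~\eqref{equ:degrees}. In both cases, the only other entries that change lie further from the diagonal. So all entries can be brought into $B_A^+$, by induction on the distance from the diagonal.
\end{proof}

\subsection{End of the proof}
We first find a potentially diagonalizable filtration on $D$. Let $\overline{h}$ be the average over $\kappa$ of the ordered vectors of Hodge--Tate weights of $V$. By weak admissibility, the vector of slopes of $D$ lies in the convex hull of the permutations of $\overline{h}$. Write it as $\sum_{w \in S_n} c_w w(\overline{h})$, with rational $c_w \geq 0$ adding up to $1$. Choose $F'/F$ such that all $c_w[F':F]$ are integers. For each $\kappa$, assign the permutation $w$ to $c_w[F':F]$ of the embeddings of $F'$ above $\kappa$, and use it to distribute the $\kappa$-weights among the basis vectors of $D$.

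For the resulting filtration, each graded piece of the $\varphi$-stable flag has equal Hodge and Newton numbers. So the filtration is admissible, and the corresponding representation is a successive extension of characters. It is potentially diagonalizable by~\cite[Lemma~1.4.3]{BLGGT}. Replacing $F$ by $F'$, we now have $g_0,g_1 \in \GL_n(F \otimes E)$ such that $V_{g_0} = V$ and $V_{g_1}$ is potentially diagonalizable.

Apply Lemma~\ref{lem:approx} over $E\langle X \rangle$ to $g_i$ and $g_i + Xc$, with $c$ small. This shows that we may perturb $g_i$ so that its leading principal minors are invertible. Right multiplication by an upper triangular matrix does not change the filtration, so we may assume $g_i \in U^-(F \otimes E)$.

Write $\beta M_i = g_i t^a h_i$ with $h_i \in \GL_n(B_E^+)$. For a general basis of $V_{g_i}$, the leading principal minors of $h_i$ are units. Since $t^a U^-(B_E^+) t^{-a} \subseteq U^-(B_E^+)$, we then have $\beta M_i \in \Sigma(E)$. The ratio $\det M_0/\det M_1$ lies in $E^\times$ by (F1). Rescaling one column of $\beta$ by a unit of $R$, which has degree zero, and rescaling one basis vector of $V_{g_1}$, we may assume $\det M_i = 1$. By Lemma~\ref{lem:decomposable}, a further small change of bases makes both $M_i$ decomposable.

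Proposition~\ref{pro:path} now gives $M \in \SL_n(R_A)$ and $g \in U^-(B_A^+)$ with $\beta M \in g t^a \GL_n(B_A^+)$. For $i = 0,1$, the matrix $g(i)^{-1}g_i$ lies in $t^a U^-(B_E^+) t^{-a}$. Multiplying $g$ on the right by the linear interpolation of these two matrices, we may assume $g(i) = g_i$.

By~\cite{Col}, the subspace $\overline{\Q}_p \otimes_{\Q_p} A$ is dense in $B_A^+/t^k$. So there are matrices $g' \in U^-(F' \otimes A)$, with $F'/F$ finite, arbitrarily close to $g$ modulo $t^k$. Adding the linear interpolation of the small matrices $g_i - g'(i)$, we may arrange that $g'(i) = g_i$ for $i = 0,1$. Since $V_{g_1}$ is potentially diagonalizable, Lemma~\ref{lem:approx} shows that $V_{g_0}$ is as well. \qed

\end{document}
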